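\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,empheq}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sy}{\mathbb{S}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator*{\argmin}{arg\,min}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{A stable proximal algorithm for solving convex optimization problems in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} In this article we identify the geometric property which lies behind the rate $\O(\tfrac1k)$ for minimizing $f(x)+g(Kx)$ by means of evaluations of $K$ and $K^*$. Smoothing and primal-dual methods derive this rate from strongly convex prox-functions. For operators acting on one space, such functions exist only when the space is isomorphic to a Hilbert space. We show that the rate holds between any two Banach spaces with the UMD property, in particular between all $L_p$ spaces and Schatten classes with $1<p<\infty$. An additional convex quadratic term is handled at the rate $\O(\tfrac1{k^2})$. For arbitrary unitarily invariant norms, including the spectral norm, we give an explicit algorithm which attains these rates up to logarithmic factors in the dimension. Conversely, we prove that for a reflexive space $E$ a deterministic method with rate $\O(\tfrac1k)$ on $L_2([0,1];E)$ exists only if $E$ has the UMD property.

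\section{Introduction}\label{secIntro}

This paper is concerned with the number of evaluations of $K$ and $K^*$ needed for solving
\begin{equation}\label{eq:primal}
\inf_{x\in X}\{f(x)+g(Kx)\},
\end{equation}
where $X$ and $Z$ are real Banach spaces, $f$ is a proper, convex and lower semicontinuous function with domain in a ball of radius $R$, $g:Z\to\R$ is convex and $L_g$-Lipschitz continuous, and $K:X\to Z$ is linear and continuous. In Hilbert spaces the answer is known. The variable smoothing algorithm of Bo\c t and Hendrich \cite{BH} has the rate $\O(\tfrac{\ln k}{k})$, the logarithm can be removed (cf.\ \cite{TD,BB}), and the order $RL_g\|K\|/k$ is optimal (cf.\ \cite{Nem92,OX}).

In other norms, Nesterov's smoothing \cite{Nes05} and Nemirovski's mirror-prox method \cite{Nem04} give the same order, provided that the unit balls of $X$ and $Z^*$ carry bounded strongly convex functions. This is a severe restriction. For $X=Z$ it forces $X$ to be isomorphic to a Hilbert space (cf.\ \cite{Kw,Pi}). On $L_p$, the same analysis with uniformly convex functions gives only the order $k^{-1/2-1/\max\{p,p'\}}$, where $p'=p/(p-1)$. Sherman \cite{Sh} overcame the restriction for $X=\ell_\infty^n$ and $Z=\ell_\infty^m$ by means of area convexity, and Jambulapati and Tian \cite{JT} extended his approach to the case when $Z$ carries the spectral norm. Their regularizers are built from the absolute values of the entries or of the coefficient matrices of $K$, and are particular to these norms. For games between a simplex and a simplex or a Euclidean ball, even the order $k^{-3/2}$ is attainable up to logarithmic factors (cf.\ \cite{KOS}). These results leave open which property of the spaces is responsible for the rate $\O(\tfrac1k)$.

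We show that it is the unconditionality of martingale differences (UMD). Let $\beta(X)$ denote the UMD constant of $X$.
\begin{itemize}
\item[(i)] If $X$ and $Z$ are UMD spaces, then $k$ evaluations of $K$ and of $K^*$ suffice for solving \eqref{eq:primal} with an error of at most $108\,\beta(X)\beta(Z)RL_g\|K\|/k$. A convex quadratic term $\frac12\ip{Qx}{x}$, accessed through $k$ evaluations of $Q$, adds at most $108\,\beta(X)^2R^2\|Q\|/k^2$ (Theorems \ref{thm:rule} and \ref{thm:rate}).
\item[(ii)] If $X$ and $Z$ are spaces of vectors or matrices of order at most $n$ with arbitrary unitarily invariant norms, then the same holds for an explicit algorithm, with $\O(\ln^3(2n))$ in place of each UMD constant (Theorem \ref{thm:explicit}).
\item[(iii)] If $E$ is reflexive and $X=Z=L_2([0,1];E)$, then a deterministic method with rate $\O(\tfrac1k)$ exists if and only if $E$ is a UMD space (Theorem \ref{thm:lower}).
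\end{itemize}
These statements count operator evaluations. As in smoothing methods, the remaining work consists of convex subproblems which involve $f$ or $g^*$, but not $K$. In (i) we make no claim on the cost of these subproblems. In (ii) they are regularized by explicit quadratic and entropy terms.

The main idea is to measure the movement of the iterates by the Rademacher average of their increments, instead of the sum of their squared norms. We replace the proximal map by a rule with memory which keeps this average bounded. Several ingredients come from earlier work. The outer iteration is that of Chambolle and Pock \cite{CP} in the accelerated form of Chen, Lan and Ouyang \cite{CLO}. Offsetting prediction errors against movement terms is the mechanism of \cite{RS,SALS}. The rule is constructed by Burkholder's method of extremal functions (cf.\ \cite{Bu}). Foster, Rakhlin and Sridharan \cite{FRS} used that method and the UMD property to bound the regret in online learning by Rademacher averages of the gradients. Selection rules with small movement were recently used in \cite{MBGM,Log} for black-box problems in which the domain and the smoothness are measured in different norms.

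The paper is organized as follows. Section \ref{secPrelim} collects the tools from Banach space theory and formulates the problem. Section \ref{secAlg} introduces stable proximal rules, the algorithm and its explicit variant. In Section \ref{secLower} we prove that the UMD property is necessary.

\section{Preliminaries of Banach space theory and problem formulation}\label{secPrelim}

By $B_X$ we denote the closed unit ball of a nonzero real Banach space $X$, and by $X^*$ its dual. The \textit{Rademacher average} of $d_1,\dots,d_k\in X$ is
$$\rho(d_1,\dots,d_k):=\Big(\E\Big\|\sum_{t=1}^k\varepsilon_td_t\Big\|^2\Big)^{1/2},$$
where $\varepsilon_1,\dots,\varepsilon_k$ are independent uniform random signs. It is a norm on $X^k$. The function $a\mapsto\rho(a_1d_1,\dots,a_kd_k)$ is convex and even in each $a_t\in\R$, hence
\begin{equation}\label{eq:contr}
\rho(a_1d_1,\dots,a_kd_k)\le\max_t|a_t|\;\rho(d_1,\dots,d_k).
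\end{equation}
In particular, deleting an argument does not increase $\rho$. For a continuous bilinear form $\mathcal B$ on a product of two Banach spaces one has
\begin{equation}\label{eq:pair}
\sum_{t=1}^k\mathcal B(d_t,e_t)=\E\,\mathcal B\Big(\sum_t\varepsilon_td_t,\sum_t\varepsilon_te_t\Big)\le\|\mathcal B\|\,\rho(d_1,\dots,d_k)\,\rho(e_1,\dots,e_k).
\end{equation}
The \textit{movement} of a finite sequence is
$$\mu(x_1,\dots,x_k):=\rho(x_1,x_2-x_1,\dots,x_k-x_{k-1}).$$

The \textit{UMD constant} $\beta(X)\in[1,+\infty]$ is the smallest $\beta$ such that
$$\Big\|\sum_t\theta_td_t\Big\|_{L_2(X)}\le\beta\,\Big\|\sum_td_t\Big\|_{L_2(X)}$$
for all finite $X$-valued martingale difference sequences $(d_t)$, with arbitrary first term, and all $\theta_t\in\{-1,1\}$. One calls $X$ a \textit{UMD space} if $\beta(X)<+\infty$. We use the following facts (cf.\ \cite[Chapters 4 and 5]{HNVW}). UMD spaces are reflexive, and $\beta(X)=\beta(X^*)=\beta(L_2([0,1];X))$. The constant does not change if only dyadic martingales are allowed, that is, those generated by a sequence of independent random signs. For $1<p<\infty$ the spaces $\ell_p$, $L_p$ and the Schatten classes $S_p$ are UMD spaces.

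We call a norm on $\R^n$ \textit{unitarily invariant} if it is invariant under permutations and sign changes of the coordinates. We use the same name for such a norm applied to the singular values of symmetric or of rectangular matrices. The dual norm is again of this type. On the space $\Sy^n$ of symmetric $n\times n$ matrices we write $\|\cdot\|_\infty$, $\|\cdot\|_1$ and $\|\cdot\|_F$ for the spectral, nuclear and Frobenius norms, and $\rho_\infty$, $\rho_1$ for the Rademacher averages in the first two. The matrix Khintchine inequality (cf.\ \cite{Tr}) states that
\begin{equation}\label{eq:khin}
\rho_\infty(d_1,\dots,d_k)\le\sqrt{1+2\lceil\ln n\rceil}\;\Big\|\sum_td_t^2\Big\|_\infty^{1/2}\quad\forall d_1,\dots,d_k\in\Sy^n.
\end{equation}

The problem under investigation is
$$(P)\qquad\inf_{x\in X}F(x),\qquad F(x):=f(x)+\tfrac12\ip{Qx}{x}+g(Kx).$$
Here $f:X\to\R\cup\{+\infty\}$ is proper, convex and lower semicontinuous with $\dom f\subseteq RB_X$, and $g:Z\to\R$ is convex and $L_g$-Lipschitz continuous. The operators $K:X\to Z$ and $Q:X\to X^*$ are linear and continuous, and $Q$ is symmetric and positive semidefinite. A problem with unbounded domain is brought into this form by adding to $f$ the indicator function of a ball containing an optimal solution. The conjugate function $g^*$ satisfies $\dom g^*\subseteq L_gB_{Z^*}$ and $g(z)=\sup_{y\in Z^*}\{\ip yz-g^*(y)\}$.

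\section{The algorithm and its variants}\label{secAlg}

\subsection{Stable proximal rules}

A \textit{proximal rule} on $X$ receives, one after another, proper, convex and lower semicontinuous functions $\varphi_1,\varphi_2,\dots$ with a common effective domain $D\subseteq B_X$. After receiving $\varphi_t$ it returns a point $x_t\in D$, which may depend on $\varphi_1,\dots,\varphi_t$. For $\sigma\ge1$ we call the rule \textit{$\sigma$-stable} if it always guarantees
\begin{equation}\label{eq:stable}
\sum_{t=1}^k\big(\varphi_t(x_t)-\varphi_t(u)\big)+\mu(x_1,\dots,x_k)\le\sigma\quad\forall u\in D\ \ \forall k\ge1.
\end{equation}
In a Hilbert space $\mu^2$ is the sum of the squared increments. The proximal point iteration $x_t=\operatorname{Prox}_{\varphi_t}(x_{t-1})$, $x_0=0$, satisfies $\sum_t(\varphi_t(x_t)-\varphi_t(u))\le\frac12-\frac12\mu^2\le1-\mu$, so it is $1$-stable. The next theorem shows that stability does not require strong convexity.

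\begin{theorem}\label{thm:rule}
Every UMD space $X$ has a $\beta(X)$-stable proximal rule.
\end{theorem}

\begin{proof}
Let $\beta:=\beta(X)$. For $t\ge0$ and $x_1,\dots,x_t,u\in B_X$ define
$$\Phi(x_1,\dots,x_t;u):=\sup\ \E\,\mu(x_1,\dots,x_t,M_1,\dots,M_r).$$
The supremum is taken over all $r\ge1$ and all $B_X$-valued martingales $(M_1,\dots,M_r)$ on finite probability spaces with $\E M_1=u$. This function has the following properties.
\begin{itemize}
\item[(a)] For $t=0$ one has $\Phi(u)\le\beta$. Indeed, the UMD inequality, averaged over the signs, gives $\E\,\mu(M_1,\dots,M_r)^2\le\beta^2\,\E\|M_r\|^2\le\beta^2$. By the triangle inequality, $\Phi$ is then finite for every $t$.
\item[(b)] $\Phi(x_1,\dots,x_t;u)\ge\mu(x_1,\dots,x_t)$, by \eqref{eq:contr}.
\item[(c)] $\Phi$ is convex and $2$-Lipschitz continuous in $x_t$, as a supremum of such functions.
\item[(d)] $\Phi$ is concave in $u$. Indeed, two martingales can be given the same length by repeating the last term. Choosing between them by an independent coin, revealed at time $1$, produces a martingale.
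\item[(e)] $\Phi(x_1,\dots,x_t,u;u)\le\Phi(x_1,\dots,x_t;u)$, since $(u,M_1,\dots,M_r)$ is a martingale whenever $\E M_1=u$.
\end{itemize}
We choose the points $x_t\in D$ successively such that
\begin{equation}\label{eq:inv}
\sum_{s=1}^t\big(\varphi_s(x_s)-\varphi_s(u)\big)+\Phi(x_1,\dots,x_t;u)\le\beta\quad\forall u\in D.
\end{equation}
By (b) this implies \eqref{eq:stable}, and by (a) it holds for $t=0$. Assume that it holds for $t-1$. For $x\in B_X$ and $u\in D$ let
$$h(x,u):=\sum_{s=1}^{t-1}\varphi_s(x_s)+\varphi_t(x)-\sum_{s=1}^t\varphi_s(u)+\Phi(x_1,\dots,x_{t-1},x;u)$$
and $C_u:=\{x\in B_X:h(x,u)\le\beta\}\subseteq D$. By (c) the sets $C_u$ are convex and closed. Since $X$ is reflexive, they are weakly compact.

By (e) and the induction hypothesis, $h(x,x)\le\beta$ for all $x\in D$. If $x$ is a convex combination of $u_1,\dots,u_m\in D$, the concavity of $h(x,\cdot)$ therefore gives $\min_ih(x,u_i)\le h(x,x)\le\beta$. Thus the convex hull of $u_1,\dots,u_m$ is covered by $C_{u_1},\dots,C_{u_m}$. Ky Fan's lemma \cite[Lemma 1]{Fan} states that a family of compact sets with this covering property in a Hausdorff topological vector space has a common point. Every $x_t\in\bigcap_{u\in D}C_u$ satisfies \eqref{eq:inv}.
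\end{proof}

\subsection{The stable proximal algorithm}

Let a $\sigma_1$-stable rule $\mathcal R_X$ on $X$ and a $\sigma_2$-stable rule $\mathcal R_{Z^*}$ on $Z^*$ be given. We write $\mathcal R[\varphi]$ for the point returned when $\varphi$ is the next function passed to the rule $\mathcal R$. Fix numbers
\begin{equation}\label{eq:kappa}
\kappa_K\ge\sigma_1\sigma_2RL_g\|K\|\quad\text{and}\quad\kappa_Q\ge\sigma_1^2R^2\|Q\|,
\end{equation}
not both zero. Dividing the norm of $X$ by $R$ and multiplying the norm of $Z$ by $L_g$ gives isometric spaces and does not change the right-hand sides in \eqref{eq:kappa}. We therefore state and analyze the algorithm for $R=L_g=1$.

\begin{empheq}[box=\fbox]{align}\label{A1}
\text{Initialization}:&\ x_{-1}=x_0=\bar x_0=0,\ \ \alpha_0=A_0=0\tag{A1}\\
\text{For }t\ge1:&\ \alpha_t=\frac1{\max\{\kappa_K,\kappa_Q/t\}},\quad A_t=A_{t-1}+\alpha_t,\notag\\
&\ \tilde x_t=x_{t-1}+\frac{\alpha_{t-1}}{\alpha_t}(x_{t-1}-x_{t-2}),\quad w_t=\frac{A_{t-1}\bar x_{t-1}+\alpha_tx_{t-1}}{A_t},\notag\\
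&\ y_t=\mathcal R_{Z^*}\Big[\frac{\sigma_2\alpha_t}{27}\big(g^*-\ip{\cdot}{K\tilde x_t}\big)\Big],\notag\\
&\ x_t=\mathcal R_X\Big[\frac{\sigma_1\alpha_t}{27}\big(f+\ip{Qw_t+K^*y_t}{\cdot}\big)\Big],\notag\\
&\ \bar x_t=\frac{A_{t-1}\bar x_{t-1}+\alpha_tx_t}{A_t}\notag
\end{empheq}

Each iteration evaluates $K$, $K^*$ and $Q$ once. The point $y_t$ plays the role which the gradient of the Moreau envelope of $g$ plays in \cite{BH}. As with variable smoothing, no accuracy has to be fixed in advance.

\begin{theorem}\label{thm:rate}
The sequence generated by \eqref{A1} satisfies
$$F(\bar x_k)-\inf F\le108\max\Big\{\frac{\kappa_K}{k},\frac{\kappa_Q}{k^2}\Big\}\quad\forall k\ge1.$$
In particular, if $X$ and $Z$ are UMD spaces, the rules of Theorem \ref{thm:rule} and equality in \eqref{eq:kappa} give
\begin{equation}\label{eq:umdrate}
F(\bar x_k)-\inf F\le108\max\Big\{\frac{\beta(X)\beta(Z)RL_g\|K\|}{k},\ \frac{\beta(X)^2R^2\|Q\|}{k^2}\Big\}\quad\forall k\ge1.
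\end{equation}
\end{theorem}

\begin{proof}
The sequence $(\alpha_t)$ is nondecreasing and $(\alpha_t/t)$ is nonincreasing. Hence
\begin{equation}\label{eq:alpha}
A_t\ge\frac{t\alpha_t}2,\qquad\alpha_t\kappa_K\le1,\qquad\frac{\alpha_t^2}{2A_t}\,\kappa_Q\le\frac{\alpha_t\kappa_Q}{t}\le1.
\end{equation}
Let $q(x):=\frac12\ip{Qx}x$ and $\mathcal L(x,y):=f(x)+q(x)+\ip y{Kx}-g^*(y)$. With $\bar y_k:=A_k^{-1}\sum_{t\le k}\alpha_ty_t$ define
$$G_k:=\sup\{\mathcal L(\bar x_k,v)-\mathcal L(u,\bar y_k):u\in\dom f,\ v\in\dom g^*\}.$$
Then $G_k\ge F(\bar x_k)-\inf F\ge0$. Further, put $d_t:=x_t-x_{t-1}$ and
$$a_k:=\frac{\mu(x_1,\dots,x_k)}{\sigma_1},\qquad b_k:=\frac{\mu(y_1,\dots,y_k)}{\sigma_2},\qquad s_k:=a_k+b_k,\qquad s_0:=0.$$

Fix $k\ge1$, $u\in\dom f$ and $v\in\dom g^*$. Since $\bar x_t-w_t=\alpha_td_t/A_t$ and $q$ is a convex quadratic function,
\begin{align*}
A_tq(\bar x_t)&=A_t\big(q(w_t)+\ip{Qw_t}{\bar x_t-w_t}\big)+\frac{\alpha_t^2}{2A_t}\ip{Qd_t}{d_t}\\
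&\le A_{t-1}q(\bar x_{t-1})+\alpha_t\big(q(u)+\ip{Qw_t}{x_t-u}\big)+\frac{\alpha_t^2}{2A_t}\ip{Qd_t}{d_t}.
\end{align*}
Summing over $t$ and using the convexity of $f$ and $g^*$, we obtain
\begin{align*}
A_k\big(\mathcal L(\bar x_k,v)-\mathcal L(u,\bar y_k)\big)
&\le\sum_{t=1}^k\alpha_t\big(f(x_t)-f(u)+\ip{Qw_t+K^*y_t}{x_t-u}\big)\\
&\quad+\sum_{t=1}^k\alpha_t\big(g^*(y_t)-g^*(v)-\ip{y_t-v}{K\tilde x_t}\big)\\
&\quad+\sum_{t=1}^k\alpha_t\ip{v-y_t}{K(x_t-\tilde x_t)}+\sum_{t=1}^k\frac{\alpha_t^2}{2A_t}\ip{Qd_t}{d_t}.
\end{align*}
By \eqref{eq:stable}, the first sum is at most $27(1-a_k)$ and the second is at most $27(1-b_k)$.

In the third sum we have $\alpha_t(x_t-\tilde x_t)=\alpha_td_t-\alpha_{t-1}d_{t-1}$. Let $e_t:=y_{t+1}-y_t$ for $t<k$ and $e_k:=v-y_k$, so that $\|e_k\|\le2$. Summation by parts, \eqref{eq:pair}, \eqref{eq:contr} and \eqref{eq:alpha} show that this sum equals
$$\sum_{t=1}^k\ip{e_t}{K(\alpha_td_t)}\le\|K\|\,(\sigma_2b_k+2)\,\alpha_k\sigma_1a_k\le a_k(b_k+2).$$
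By \eqref{eq:pair} we also have $\sum_t\ip{Qd_t}{d_t}\le\|Q\|\sigma_1^2a_k^2\le\kappa_Qa_k^2$. These terms are nonnegative, so \eqref{eq:alpha} bounds the fourth sum by $a_k^2$. Taking the supremum over $u$ and $v$ yields
\begin{equation}\label{eq:boot}
0\le A_kG_k\le54-27s_k+s_k(s_k+2)\quad\forall k\ge1.
\end{equation}

We conclude by induction. Suppose that $s_{k-1}\le3$, which is true for $k=1$. All increments have norm at most $2$, hence $s_k\le s_{k-1}+4\le7$. Now \eqref{eq:boot} gives $0\le A_kG_k\le54-18s_k$. Therefore $s_k\le3$ and $G_k\le54/A_k\le108/(k\alpha_k)$, which is the assertion.
\end{proof}

For $K=0$, the estimate \eqref{eq:umdrate} gives the rate $\O(\tfrac1{k^2})$ for convex quadratic functions on balls of $\ell_p$ and $S_p$, for every $1<p<\infty$. For general convex functions with Lipschitz continuous gradient and $2<p<\infty$, no black-box method improves on the order $k^{-1-2/p}$ (cf.\ \cite{GN}). In these spaces, unlike in Hilbert spaces, quadratic functions are thus not the hardest smooth convex functions.

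\subsection{The case when the norms are unitarily invariant}

In this subsection we replace the function $\Phi$ by explicit regularizers. Let $X=\Sy^n$ carry a unitarily invariant norm $\|\cdot\|$, and let $\nu_r$ be the norm of an orthogonal projection of rank $r$.

We use the standard splitting of the spectrum into dyadic groups. A \textit{block} is a pair $j=(\theta_j,r_j)$, where $\theta_j\in\{-1,1\}$ and $r_j\in\{1,2,4,\dots\}$ with $r_j\le n$. Define
$$\Xi:=\big\{\xi=(\xi^j)_j:\ \xi^j\in\Sy^n,\ 0\preceq\xi^j\preceq I,\ \tr\xi^j\le r_j\big\},\qquad\Lambda\xi:=\sum_j\frac{\theta_j}{\nu_{r_j}}\,\xi^j.$$
Then $B_X\subseteq\Lambda\Xi$. Indeed, let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the eigenvalues of the positive or of the negative part of $x\in B_X$. Since $\lambda_r\nu_r\le1$, the spectral piece belonging to the indices $r\le i<2r$, multiplied by $\nu_r$, lies between $0$ and $I$ and has rank at most $r$.

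For $d\in\Sy^n$, the sum of the $i$ largest singular values is at most $\min\{i,r\}(\|d\|_\infty+\|d\|_1/r)$. Unitarily invariant norms are monotone with respect to these sums (Ky Fan's dominance theorem), hence
\begin{equation}\label{eq:dom}
\|d\|\le\nu_r\Big(\|d\|_\infty+\frac{\|d\|_1}r\Big).
\end{equation}

For positive definite matrices let $\KL(p,p'):=\tr(p\ln p-p\ln p'-p+p')$, and put $p^j(\xi):=\xi^j/r_j+I/n$. By $\Pi_+(d)$ we denote the orthogonal projection onto the span of the eigenvectors of $d$ with positive eigenvalues. In the following rule the updates are carried out for every block $j$.

\begin{empheq}[box=\fbox]{align}\label{A2}
\text{Initialization}:&\ \xi_0^j=P_0^j=0,\quad p_0^j=W_0^j=M_0^j=I/n\tag{A2}\\
\text{For }t\ge1:&\ \xi_t=\argmin_{\xi\in\Xi}\Big\{\varphi_t(\Lambda\xi)+\sum_j\Big[\tr\big(W^j_{t-1}(\xi^j-\xi^j_{t-1})^2\big)\notag\\
&\hspace{2.6cm}+5\KL\big(p^j(\xi),p^j_{t-1}\big)+4\tr\big(P^j_{t-1}p^j(\xi)\big)\Big]\Big\},\notag\\
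&\ x_t=\Lambda\xi_t,\quad p^j_t=p^j(\xi_t),\quad P_t^j=\Pi_+(p_t^j-M_{t-1}^j),\notag\\
&\ W_t^j=W_{t-1}^j+\tfrac12(W_{t-1}^j)^{1/2}(\xi_t^j-\xi_{t-1}^j)^2(W_{t-1}^j)^{1/2},\notag\\
&\ M_t^j=M_{t-1}^j+(M_{t-1}^j)^{1/2}P_t^j(M_{t-1}^j)^{1/2}\notag
\end{empheq}

The minimizer exists because $\Xi$ is compact and $D\subseteq\Lambda\Xi$. The weight $W_t^j$ grows in the directions in which the iterates have moved, in the spirit of adaptive preconditioning (cf.\ \cite{DHS}), and controls the spectral norm. The term with $P^j_{t-1}$ keeps a common upper bound of the matrices $p^j_t$ small, as Doob's inequality does for matrix martingales (cf.\ \cite{Ju}). Together with the entropy, it controls the nuclear norm. Both mechanisms rely on the following lemma.

\begin{lemma}\label{lem:growth}
Let $W_0=I/n$ and $W_t=W_{t-1}+W_{t-1}^{1/2}H_tW_{t-1}^{1/2}$, where $0\preceq H_t\preceq I$ for $t=1,\dots,k$. Then
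$$\Big\|\sum_{t=1}^kH_t\Big\|_\infty^{1/2}\le2+\tfrac12\ln(n\tr W_k).$$
\end{lemma}

\begin{proof}
Let $w:=\tr W_k\ge1$, $\Delta_t:=W_t-W_{t-1}$ and $R_t:=(W_t+\lambda I)^{-1}$ for $\lambda>0$. The matrix $B:=R_{t-1}^{1/2}\Delta_tR_{t-1}^{1/2}$ satisfies $0\preceq B\preceq I$, hence
$$R_{t-1}-R_t=R_{t-1}^{1/2}\big(I-(I+B)^{-1}\big)R_{t-1}^{1/2}\succeq\tfrac12R_{t-1}\Delta_tR_{t-1}.$$
For a Euclidean unit vector $v$ it follows that
$$\sum_{t=1}^k|\Delta_t^{1/2}R_{t-1}v|^2\le\frac2{1/n+\lambda}-\frac2{w+\lambda}\le2\min\Big\{n,\frac1\lambda,\frac w{\lambda^2}\Big\}.$$
We have $\ip v{H_tv}=|\Delta_t^{1/2}W_{t-1}^{-1/2}v|^2$ and $W_{t-1}^{-1/2}=\frac1\pi\int_0^\infty\lambda^{-1/2}R_{t-1}\,d\lambda$. Apply Minkowski's integral inequality and split the integral at $1/n$ and $w$. This gives
$$\Big(\sum_{t=1}^k\ip v{H_tv}\Big)^{1/2}\le\frac{\sqrt2}\pi\big(2+\ln(nw)+2\big),$$
and $\sqrt2/\pi\le\frac12$.
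\end{proof}

\begin{theorem}\label{thm:explicit}
There is an absolute constant $c$ such that, for every unitarily invariant norm on $\Sy^n$, the proximal rule \eqref{A2} is $c\ln^3(2n)$-stable.
\end{theorem}

\begin{proof}
Let $\ell:=2+\frac12\ln n$. By $c_1,c_2$ we denote absolute constants. Fix $k\ge1$ and $u\in D$, and choose $\zeta\in\Xi$ with $u=\Lambda\zeta$.

The quadratic and the entropy terms in \eqref{A2} are Bregman distances of convex functions which are differentiable near $\Xi$. The optimality condition for $\xi_t$ and the three-point identity therefore bound $\sum_{t\le k}(\varphi_t(x_t)-\varphi_t(u))$ by the sum over all blocks of $\Sigma_1+5\Sigma_2+4\Sigma_3$. Here we omit the index $j$, write $d_t:=\xi_t-\xi_{t-1}$ and $\hat p:=\zeta/r+I/n$, and set
\begin{align*}
\Sigma_1&:=\sum_{t=1}^k\tr\Big(W_{t-1}\big((\zeta-\xi_{t-1})^2-(\zeta-\xi_t)^2-d_t^2\big)\Big),\\
\Sigma_2&:=\sum_{t=1}^k\big(\KL(\hat p,p_{t-1})-\KL(\hat p,p_t)-\KL(p_t,p_{t-1})\big),\\
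\Sigma_3&:=\sum_{t=1}^k\tr\big(P_{t-1}(\hat p-p_t)\big).
\end{align*}
There are $\O(\ell)$ blocks. In view of \eqref{eq:dom}, it suffices to prove for each of them that
\begin{equation}\label{eq:block}
\Sigma_1+5\Sigma_2+4\Sigma_3+\rho_\infty(d_1,\dots,d_k)+\tfrac1r\rho_1(d_1,\dots,d_k)\le(c_1+c_2)\ell^2.
\end{equation}
The traces of $\hat p$ and $p_t$ lie in $[1,2]$. Put $V_t:=p_t^{1/2}$ and
$$w:=\tr W_k,\qquad h:=\sum_{t=1}^k\|V_t-V_{t-1}\|_F^2,\qquad m:=1+\sum_{t=1}^k\tr(P_tp_t).$$
The matrix $\overline M:=M_k+\sum_{t=1}^k(p_t-M_{t-1})_+$ satisfies
\begin{equation}\label{eq:major}
p_t\preceq\overline M\quad(0\le t\le k),\qquad\tr M_k\le\tr\overline M=m,
\end{equation}
because $\tr(M_t-M_{t-1})=\tr(P_tM_{t-1})$ and $\tr(p_t-M_{t-1})_+=\tr(P_t(p_t-M_{t-1}))$.

We first estimate the three sums. We have $(\zeta-\xi_t)^2\preceq I$, $W_t\succeq W_{t-1}$ and $\tr(W_{t-1}d_t^2)=2\tr(W_t-W_{t-1})$. Summation by parts gives
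$$\Sigma_1\le1+(w-1)-2(w-1)=2-w.$$
The scalar inequality $a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$, applied in the eigenbases of the two matrices, yields $\KL(p_t,p_{t-1})\ge\|V_t-V_{t-1}\|_F^2$. Since $\KL(\hat p,I/n)\le2\ln(2n)\le4\ell$, we get
$$\Sigma_2\le4\ell-h.$$
Further,
$$\tr(P_{t-1}p_t)=\|P_{t-1}V_t\|_F^2\ge\tfrac12\tr(P_{t-1}p_{t-1})-\|V_t-V_{t-1}\|_F^2$$
and $\sum_{t=1}^k\tr(P_{t-1}p_{t-1})\ge m-3$. Lemma \ref{lem:growth}, applied to $(M_t)$, and \eqref{eq:major} give $\|\sum_{t\le k}P_t\|_\infty\le(\ell+\frac12\ln m)^2$. Using $(\ln m)^2\le\frac m4+5$ for $m\ge1$, we obtain
$$\Sigma_3\le2\big(\ell+\tfrac12\ln m\big)^2-\frac{m-3}2+h\le4\ell^2+7-\frac m4+h.$$
Altogether,
\begin{equation}\label{eq:sums}
\Sigma_1+5\Sigma_2+4\Sigma_3\le c_1\ell^2-w-m-h.
\end{equation}

We turn to the Rademacher averages. By \eqref{eq:khin} and Lemma \ref{lem:growth} with $H_t=d_t^2/2$,
\begin{equation}\label{eq:rhoinf}
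\rho_\infty(d_1,\dots,d_k)\le\sqrt{8\ell}\,\big(\ell+\tfrac12\ln w\big)\le c_2\ell^2+w,
\end{equation}
where we used $\ln w\le\sqrt w$. For the nuclear norm write
$$\tfrac1rd_t=p_t-p_{t-1}=V_t(V_t-V_{t-1})+(V_t-V_{t-1})V_{t-1}.$$
By \eqref{eq:major}, $V_t=\overline M^{1/2}B_t$ with $\|B_t\|_\infty\le1$. Consequently,
$$\E\Big\|\sum_t\varepsilon_tV_t(V_t-V_{t-1})\Big\|_1^2\le\tr\overline M\cdot\E\Big\|\sum_t\varepsilon_tB_t(V_t-V_{t-1})\Big\|_F^2\le mh.$$
After transposition, the same bound holds for the terms $(V_t-V_{t-1})V_{t-1}$. Thus
$$\tfrac1r\rho_1(d_1,\dots,d_k)\le2\sqrt{mh}\le m+h.$$
Adding this estimate to \eqref{eq:sums} and \eqref{eq:rhoinf} proves \eqref{eq:block}.
\end{proof}

A stable rule restricts to every subspace, since $D$ is arbitrary. Vectors are identified with diagonal matrices. A rectangular matrix $x$ with $s$ singular values is identified with $\left(\begin{smallmatrix}0&x\\x^T&0\end{smallmatrix}\right)$, and the given norm is applied to the $s$ largest singular values of the latter. This changes the norm, and hence the stability constant, by a factor of at most $2$. Therefore, for \textit{any} two unitarily invariant norms on vectors or matrices of order at most $n$, algorithm \eqref{A1} with the rule \eqref{A2} satisfies
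\begin{equation}\label{eq:matrixrate}
F(\bar x_k)-\inf F=\O\Big(\ln^6(2n)\Big(\frac{RL_g\|K\|}k+\frac{R^2\|Q\|}{k^2}\Big)\Big).
\end{equation}

One example is the spectral norm regression problem $\inf\{\|Kx-b\|_\infty:\|x\|_\infty\le1\}$, for an arbitrary linear map $K$ between matrix spaces. Another is the box-spectraplex problem of \cite{JT}, in which $x\in[-1,1]^n$, $Kx=\sum_ix_iC_i$ with symmetric matrices $C_i$, and $g(z)=\lambda_{\max}(z-b)$. The method of \cite{JT} uses the matrices $|C_i|$ and its rate is governed by $\|\sum_i|C_i|\|_\infty$. Its authors ask whether access to the $|C_i|$ can be avoided. Estimate \eqref{eq:matrixrate} shows that it can, as far as the number of iterations is concerned. It also replaces their constant by the operator norm $\|K\|$, which is never larger. For $C_i=e_0e_i^T+e_ie_0^T$, with $e_0,\dots,e_n$ orthonormal, the two constants are $n$ and $\sqrt n$.

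\subsection{The problem with more than one composite term}

Consider the objective $f(x)+\sum_{i=1}^mg_i(K_ix)$, where $K_i:X\to Z_i$ are nonzero operators between UMD spaces and $g_i$ is convex and $L_i$-Lipschitz continuous with $L_i>0$. We endow $Z:=Z_1\times\dots\times Z_m$ with the norm given by
$$\|z\|^2=\sum_{i=1}^m\frac{L_i}{\|K_i\|}\|z_i\|^2.$$
Then $\beta(Z)=\max_i\beta(Z_i)$. Both the norm of $K=(K_1,\dots,K_m)$ and the Lipschitz constant of $g(z)=\sum_ig_i(z_i)$ are at most $(\sum_iL_i\|K_i\|)^{1/2}$. Hence \eqref{eq:umdrate} holds with $\sum_iL_i\|K_i\|$ in place of $L_g\|K\|$.

\section{The necessity of the UMD property}\label{secLower}

In this section $Q=0$, $R=L_g=1$ and $\|K\|\le1$. A \textit{$k$-step method} knows $f$ and $g$ and may perform arbitrary deterministic computations. For $t=1,\dots,k$ it chooses a query $(x_t,y_t)\in X\times Z^*$, depending on the previous answers, and receives $(Kx_t,K^*y_t)$. It then returns a point $\hat x\in X$. Let $\operatorname{err}_k(X,Z)$ be the infimum, over all $k$-step methods, of the worst-case value of $F(\hat x)-\inf F$.

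\begin{theorem}\label{thm:lower}
Let $E$ be a reflexive Banach space and $X=L_2([0,1];E)$. Then
$$\frac{\beta(E)}{16}\le\liminf_{k\to\infty}\,k\operatorname{err}_k(X,X)\le\sup_{k\ge1}\,k\operatorname{err}_k(X,X)\le216\,\beta(E)^2.$$
In particular, the rate $\O(\tfrac1k)$ is attainable on $X$ if and only if $E$ is a UMD space.
\end{theorem}

We first construct two martingales whose pairing alternates between two values. For functions of independent uniform variables $\omega_0,\omega_1,\ldots\in[0,1]$, let $\E_j$ denote the conditional expectation given $\omega_0,\dots,\omega_j$. The bracket $\ip\cdot\cdot$ now denotes the duality between $L_2(E^*)$ and $L_2(E)$.

\begin{lemma}\label{lem:zigzag}
Let $0<b<\beta(E)$. There exists $m\in\N$ with the following property. For every $n\ge1$ there are $\xi\in L_2([0,1]^{2n+1};E)$ and $\eta\in L_2([0,1]^{2n+1};E^*)$ of norm at most $1$, and numbers $c\in\R$ and $\delta\ge\frac b{8(m+n)}$, such that for $0\le j\le2n$
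$$\ip\eta{\E_j\xi}=\begin{cases}c,&\text{if $j$ is even},\\c+\delta,&\text{if $j$ is odd}.\end{cases}$$
\end{lemma}

\begin{proof}
There is a dyadic martingale $\xi'=\sum_jd_j$ of norm $1$ which has a transform by signs of norm larger than $b$. Multiplying by an independent random sign, we may assume that $\xi'$ has mean zero. The differences carrying one of the two signs add up to a function $o$ with $\|o\|>b/2$. By inserting unused variables we can arrange that the filtration is generated by independent signs $v_1,\dots,v_{2m}$, that $o=\sum_{j\text{ odd}}d_j$, and that $v_{2m}$ is unused.

Choose an $E^*$-valued function $\eta'$ of $v_1,\dots,v_{2m-1}$ with $\|\eta'\|=1$ and $\ip{\eta'}o=\|o\|$. Take unit vectors $e\in E$ and $e^*\in E^*$ with $e^*(e)=1$, and put
$$\xi'':=\xi'+v_{2m}e,\qquad\eta'':=\eta'-\ip{\eta'}{\xi'}v_{2m}e^*.$$
These functions have norm at most $2$, and $\ip{\eta''}{\xi''}=0$. For $j\in\mathbb Z$ let $S_j:=\ip{\eta''}{\E[\xi''\mid v_l,\ l\le j]}$. Then $S_j=0$ unless $0<j<2m$, and
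$$\sum_{j\text{ odd}}S_j-\sum_{j\text{ even}}S_j=\ip{\eta''}o=\|o\|>\frac b2.$$

We now shift time at random. Let $\omega_0$ generate an index $i$, uniform on $\{-n,\dots,m-1\}$, together with the signs $v_l$ for $l\le2i$. For $l>2i$ let $v_l$ be the sign of $\omega_{l-2i}-\frac12$. Put $\xi:=\frac12\E_{2n}\xi''$ and $\eta:=\frac12\E_{2n}\eta''$. Given $i$, the variables $\omega_0,\dots,\omega_j$ reveal exactly the signs $v_l$ with $l\le j+2i$. Therefore
$$\ip\eta{\E_j\xi}=\frac1{4(m+n)}\sum_{i=-n}^{m-1}S_{j+2i}\qquad(0\le j\le2n).$$
This sum contains every index strictly between $0$ and $2m$ which has the parity of $j$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Since $\tilde x_1=0$, performing $j$ iterations of \eqref{A1} takes $2j-1$ queries. The upper bound thus follows from Theorems \ref{thm:rule} and \ref{thm:rate} and from $\beta(X)=\beta(E)$.

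For the lower bound we use a resisting oracle, as in \cite{Nem92}, which here hides a filtration inside $K$. Fix $0<b<\beta(E)$ and a $k$-step method, and apply Lemma \ref{lem:zigzag} with $n:=k+1$.

\textit{The instances.} For a path $\pi=(\pi_1,\dots,\pi_n)\in\N^n$ let $\pi|l$ be its initial segment of length $l$. Consider independent uniform variables $\omega_{j,s}$, indexed by $0\le j\le2n$ and by the finite sequences $s$ of natural numbers. Their product space $\Omega$ is isomorphic to $[0,1]$ as a measure space. We may thus take $X=L_2(\Omega;E)$ and, since $E$ is reflexive, $X^*=L_2(\Omega;E^*)$. For $E$- or $E^*$-valued functions $\psi$ on $[0,1]^{2n+1}$ define the isometric embeddings
$$U_\pi\psi:=\psi\big((\omega_{j,\pi|\lfloor j/2\rfloor})_{j=0}^{2n}\big),\qquad V_\pi\psi:=\psi\big((\omega_{j,\pi|\lceil j/2\rceil})_{j=0}^{2n}\big).$$
Their adjoints $U_\pi^*$ and $V_\pi^*$ integrate out all other variables. If the longest common initial segment of $\pi$ and $\pi'$ has length $l$, then
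\begin{equation}\label{eq:overlap}
U_\pi^*U_{\pi'}=\E_{\min\{2l+1,2n\}},\qquad V_\pi^*V_{\pi'}=\E_{2l}.
\end{equation}
Let $f$ be the indicator function of the closed convex hull of $\{U_{\pi'}\xi:\pi'\in\N^n\}$, and let
$$g(z):=\sup_{\pi'\in\N^n}\ip{V_{\pi'}\eta}z.$$
Then $\dom f\subseteq B_X$ and $g$ is convex and $1$-Lipschitz continuous. The operator $K_\pi:=V_\pi U_\pi^*$ has norm at most $1$. By \eqref{eq:overlap} and Lemma \ref{lem:zigzag},
\begin{equation}\label{eq:values}
g(K_\pi U_\pi\xi)=c,\qquad\ip{V_\pi\eta}{K_\pi U_{\pi'}\xi}=c+\delta\quad\forall\pi'\ne\pi.
\end{equation}
The truncated operator $K^t:=V_\pi\E_{2t}U_\pi^*$ has norm at most $1$ and depends only on $\pi|t$. Moreover, $K^n=K_\pi$.

\textit{Corrections.} Given the queries $(x_s,y_s)$, $s\le t$, there is a constant $C_t>0$ with the following property. For every operator $T$ on $X$ there is an operator $T'$ such that
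\begin{equation}\label{eq:corr}
T'x_s=Tx_s,\quad T'^*y_s=T^*y_s\quad(s\le t),\qquad\|T'\|\le C_t\max_{s\le t}\max\{\|Tx_s\|,\|T^*y_s\|\}.
\end{equation}
Indeed, let $P$ be a projection onto the span of the $x_s$, and let $P'$ be a projection whose adjoint has the span of the $y_s$ as its range. Then $T':=TP+P'T-P'TP$ has these properties.

\textit{The answers.} Fix $0<\gamma\le1/n$. After seeing the $t$-th query, we choose $\pi_t$ such that, for every continuation $\pi$ of $(\pi_1,\dots,\pi_t)$,
\begin{equation}\label{eq:small}
\|(I-\E_{2t})U_\pi^*x_s\|\le\frac\gamma{C_t},\qquad\|(I-\E_{2t})V_\pi^*y_s\|\le\frac\gamma{C_t}\qquad(s\le t).
\end{equation}
To see that this is possible, approximate the $x_s$ and $y_s$ within $\gamma/(2C_t)$ by functions of finitely many variables. Choose a number $\pi_t$ which occurs in none of the indices of these variables. For the approximations the left-hand sides in \eqref{eq:small} then vanish, and $\|I-\E_{2t}\|\le2$.

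Put $J_1:=K^1$. Once $\pi_{t+1}$ has been chosen, let
$$T:=K^{t+1}-K^t=V_\pi(\E_{2t+2}-\E_{2t})U_\pi^*,\qquad J_{t+1}:=J_t+T-T',$$
with $T'$ as in \eqref{eq:corr}. Since $\E_{2t+2}-\E_{2t}=\E_{2t+2}(I-\E_{2t})$, the estimates \eqref{eq:small} give $\|T'\|\le\gamma$. The operators $J_{t+1}$ and $J_t$ give the same answers to the first $t$ queries, and $\|J_t-K^t\|\le n\gamma\le1$ for all $t\le n$. We answer the $t$-th query according to the operator $\frac12J_t$, whose norm is at most $1$.

\textit{The error.} After $k$ queries the method returns $\hat x$. We may assume $\hat x\in\dom f$, since otherwise the error is infinite. Then $\hat x$ lies within $\gamma$ of a convex combination of finitely many points $U_{\pi'}\xi$. Choose the last entry $\pi_n$ such that $\pi$ differs from all these $\pi'$, and let $K:=\frac12J_n$. This operator is admissible and consistent with all answers. As $g$ is positively homogeneous, \eqref{eq:values} yields
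$$2F(\hat x)\ge\ip{V_\pi\eta}{J_n\hat x}\ge c+\delta-(n+1)\gamma,\qquad2F(U_\pi\xi)\le c+n\gamma.$$
Letting $\gamma\downarrow0$, we obtain
\begin{equation}\label{eq:final}
\operatorname{err}_k(X,X)\ge\frac\delta2\ge\frac b{16(m+k+1)}\quad\forall k\ge1.
\end{equation}
The number $m$ does not depend on $k$, and $b<\beta(E)$ was arbitrary. This completes the proof.
\end{proof}

There are uniformly convex spaces without the UMD property (cf.\ \cite{Bo}). By Theorem \ref{thm:lower}, uniform convexity therefore cannot replace the UMD property in \eqref{eq:umdrate}.

Finally, suppose that $X$ and $Z$ contain complemented infinite-dimensional Hilbert spaces. Composing with the embeddings and projections transfers \eqref{eq:final} for $E=\R$ to the pair $(X,Z)$, up to a constant factor. This applies to $L_p[0,1]$ and $S_p$. Hence, for all $1<p,q<\infty$, both $\operatorname{err}_k(L_p,L_q)$ and $\operatorname{err}_k(S_p,S_q)$ are of exact order $\frac1k$.

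\end{document}
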